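# Cusp forms of level one with monodromy group $E_7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are infinitely many regular algebraic cuspidal automorphic representations of $\mathrm{PGL}_{56}$ over $\mathbb Q$ which are unramified at every prime and whose $313$-adic monodromy group is $E_7$. They are obtained as congruences to a lift of a Hilbert modular form over a field of degree seven.

## 1. Introduction

A basic question on automorphic forms of level one is which groups govern their Hecke eigenvalues. Let $\Pi_n$ be the set of self-dual regular algebraic cuspidal automorphic representations of $\mathrm{PGL}_n(\mathbb A_{\mathbb Q})$ unramified at all finite places. To $\pi\in\Pi_n$, a prime $l$ and an isomorphism $\iota:\overline{\mathbb Q}_l\cong\mathbb C$ is attached a Galois representation $r_{l,\iota}(\pi)$, unramified outside $l$ and crystalline at $l$. We call the derived group of the Zariski closure of its image the *monodromy group*. It is the Galois-theoretic counterpart of the Sato–Tate group of Chenevier and Renard [CR].

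The Hodge–Tate weights of $r_{l,\iota}(\pi)$ are distinct. So if $r_{l,\iota}(\pi)$ is irreducible, the weights of the monodromy group have multiplicity one. By the classification in [Ho], the only exceptional simple groups which can then occur are $G_2$ with $n=7$ and $E_7$ with $n=56$. Level one forms of type $G_2$ appear in [CR] and [Ch]. We settle the remaining case.

**Theorem 1.1** (Theorem 8.2). *Let $p=313$ and fix $\iota:\overline{\mathbb Q}_p\cong\mathbb C$. There are infinitely many $\pi\in\Pi_{56}$ such that the monodromy group of $r_{p,\iota}(\pi)$ is the simply connected group $E_7$ in its $56$-dimensional representation.*

Serre [Se] asked whether exceptional groups occur as motivic Galois groups. If ramification is allowed, there are constructions by Dettweiler and Reiter [DR] for $G_2$, and by Yun [Y] for $G_2$, $E_7$ and $E_8$. Patrikis [Pa] obtained geometric Galois representations of every exceptional type. In [BCE+], compatible systems of type $E_6$ were constructed by combining the lifting method of Khare and Wintenberger [KW] with a minuscule representation. In level one, Shan [Sh] studied $F_4$ under Arthur's conjectures. Boxer, Calegari and Gee [BCG] produced level one forms from congruences to symmetric power lifts. Our final step follows [BCE+] and [BCG].

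To reach level one in this way we need an automorphic mod $p$ representation with values in $E_7$ which is ramified only at $p$ and is irreducible over $\mathbb Q(\zeta_p)$. Finding one is the main difficulty. No proper connected subgroup of $E_7$ is irreducible in dimension $56$, so lifts of level one forms from smaller groups are of no use.

We use the disconnected subgroup $\mathrm{SL}_2^7\rtimes\Gamma$, where $\Gamma$ is the non-abelian group of order $21$, together with a $\Gamma$-extension of $\mathbb Q$ ramified only at $313$. The required representation then comes from a Hilbert modular form $f$ over a septic subfield. Its automorphy involves a triple product of conjugates of $f$. We handle this by choosing $f$ congruent to a CM form modulo $3$.

Section 2 collects the lifting theorems that we quote. Section 3 describes the subgroup of $E_7$. We construct $f$ in Section 4, study the resulting mod $p$ representation in Section 5, and prove its automorphy in Section 6. Section 7 gives local crystalline lifts, and Section 8 contains the main results.

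**Notation.** We write $G_L$ for the absolute Galois group of a field $L$, and $I_L$ for the inertia group if $L$ is local. We abbreviate $G_{\mathbb Q_p}$, $I_{\mathbb Q_p}$ to $G_p$, $I_p$. The $l$-adic cyclotomic character $\varepsilon_l$ has Hodge–Tate weight $1$. Throughout,
$$p=313,\qquad p-1=2^3\cdot3\cdot13,\qquad p+1=2\cdot157 .$$
Let $\omega$ be the reduction of $\varepsilon_p$, let $\chi$ be the quadratic character of $\mathbb Q(\sqrt p)$, and put $\bar\mu=\omega\chi=\omega^{157}$. A tilde over a character denotes its Teichmüller lift. Complex conjugation is denoted by $c$.

## 2. Lifting theorems

We use the terminology of [BLGGT]. For two lifts of a local mod $l$ representation, $\rho_1\sim\rho_2$ means that they lie on a common component of the lifting ring. In residue characteristic $l$ one uses the potentially crystalline lifting ring. We abbreviate "potentially diagonalizable" to PD. A polarized mod $l$ representation is *PD automorphic* if it has an automorphic lift which is PD at all places above $l$.

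**Lemma 2.1** ([BLGGT, §§1.3, 1.4, Lemma 2.2.2], [GK, Lemma 4.4.1]).

1. *The relation $\sim$ is preserved by restriction and tensor product. Away from $l$, any two unramified lifts are related, and related lifts have the same semisimplification on inertia. Above $l$, any two ordinary crystalline lifts of the trivial representation with the same Hodge–Tate weights are related.*
2. *The property PD is preserved by $\sim$, direct sum, tensor product and induction, and can be checked over a finite extension. It holds for potentially crystalline representations with a full invariant flag, and for two-dimensional potentially Barsotti–Tate representations.*
3. *Let $L'/L$ be a solvable Galois extension of CM or totally real fields. A polarized representation of $G_L$ which is irreducible on $G_{L'}$ is automorphic if and only if its restriction to $G_{L'}$ is.*

A finite subgroup $\Delta\subset\mathrm{GL}_n(\overline{\mathbb F}_l)$ is *adequate* if $H^1(\Delta,\overline{\mathbb F}_l)$, $H^0(\Delta,\mathfrak{sl}_n)$ and $H^1(\Delta,\mathfrak{sl}_n)$ vanish and the semisimple elements of $\Delta$ span $M_n(\overline{\mathbb F}_l)$. In the next two theorems $E$ is an imaginary CM field with maximal totally real subfield $E^+$, the prime $l$ is odd, and $\zeta_l\notin E$.

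**Theorem 2.2** ([Th], [BLGGT, Theorem 2.3.1]). *Let $r,r'$ be regular algebraic polarized $l$-adic representations of $G_E$ with the same polarized reduction $\bar r$. Suppose that $\bar r(G_{E(\zeta_l)})$ is adequate and that $r|_{G_{E_v}}\sim r'|_{G_{E_v}}$ for all finite $v$. If $r'$ is automorphic, then so is $r$.*

**Theorem 2.3** ([BLGGT, Theorems 4.2.1, 4.4.1, 2.3.2]). *Let $(\bar r,\bar\nu)$ be a PD automorphic polarized mod $l$ representation of $G_E$ of dimension $n$. Suppose that $l>2(n+1)$ and that $\bar r|_{G_{E(\zeta_l)}}$ is irreducible.*

1. *Every regular algebraic polarized lift of $(\bar r,\bar\nu)$ which is PD above $l$ is automorphic.*
2. *Let $S$ be a finite set of places of $E^+$, split in $E$ and containing those above $l$. Let $\nu$ be an algebraic lift of $\bar\nu$, and suppose that $\bar r$ and $\nu$ are unramified outside $S$. For $v\in S$ choose $\tilde v\mid v$ and a lift $\rho_v$ of $\bar r|_{G_{E_{\tilde v}}}$, which is PD with distinct Hodge–Tate weights if $v\mid l$. Then $\bar r$ has an automorphic lift $r$ with multiplier $\nu$, unramified outside $S$, such that $r|_{G_{E_{\tilde v}}}\sim\rho_v$ for all $v\in S$.*
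3. *In (2), suppose that $S$ consists of the places above $l$ and that the $\rho_v$ are crystalline. Consider the polarized deformations with multiplier $\nu$ which are unramified outside $S$ and lie locally on the components of the $\rho_v$. Their universal deformation ring is finite over $\mathbb Z_l$.*

**Theorem 2.4** ([BD, Théorème 3.2.2]). *Let $F$ be totally real, and let $\bar\tau:G_F\to\mathrm{GL}_2(\overline{\mathbb F}_3)$ be modular and irreducible on $G_{F(\zeta_3)}$. Let $\nu$ be a lift of $\det\bar\tau$ with $\nu\varepsilon_3^{-1}$ of finite order. Let $S$ be a finite set of places containing those above $3$ and those where $\bar\tau$ or $\nu$ ramifies. For $v\in S$ let $\tau_v$ be a local lift with determinant $\nu$, which is ordinary and crystalline of weights $\{0,1\}$ if $v\mid3$. Then $\bar\tau$ has a lift attached to a Hilbert newform of parallel weight $2$, with determinant $\nu$, which is unramified outside $S$, is ordinary above $3$, and has the same Weil–Deligne inertial type as $\tau_v$ for all $v\in S$.*

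Let $K/\mathbb Q_p$ be totally ramified of degree $e$, and let $\psi$ be a fundamental character of level two of $I_K$. We write
$$[a,b]=\psi^{a+pb}.$$
Thus $\omega_K=[1,1]$ is the fundamental character of level one, and $\omega|_{I_K}=[e,e]$.

**Lemma 2.5.** *Suppose that $\bar r:G_K\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ has a potentially crystalline lift of weights $\{0,1\}$ and type $\tilde\omega_K^{k_1}\oplus\tilde\omega_K^{k_2}$, where $0<k_1-k_2<p-1$. Then there is an integer $0\le x\le e$ such that, with $A=k_1+x$ and $B=k_2+e-x$, the characters of $\bar r^{\rm ss}|_{I_K}$ are*
$$[A,A],\ [B,B]\quad\text{if $\bar r$ is reducible},\qquad [A,B],\ [B,A]\quad\text{if $\bar r$ is irreducible}.$$

*Proof.* Put $n=k_1-k_2$. The reduction of the type has constituents $\mathrm{Sym}^n\otimes\det^{k_2}$ and $\mathrm{Sym}^{p-1-n}\otimes\det^{k_1}$. By [GK, Theorem A], one of them is a Serre weight of $\bar r$. By [GLS], if $\mathrm{Sym}^s\otimes\det^t$ is a Serre weight, then for some $1\le y\le e$ the characters of $\omega_K^{-t}\bar r^{\rm ss}|_{I_K}$ are $\omega_K^{s+y},\omega_K^{e-y}$ in the reducible case, and $[s+y,e-y],[e-y,s+y]$ in the irreducible case. Substituting the two weights gives the assertion. ∎

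**Lemma 2.6.** *If $[a,b]=1$ and $|a|,|b|\le1000$, then $a$ is within $6$ of a multiple of $312$.*

*Proof.* The numbers $m=(pa+b)/(p^2-1)$ and $n=(a+pb)/(p^2-1)$ are integers of absolute value at most $3$, and $a=312m+(m-n)$. ∎

## 3. A subgroup of $E_7$

Let $G\subset\mathrm{Sp}(V)$ be the split simply connected group of type $E_7$ over $\mathbb Z_p$, with $V$ of rank $56$. Let $\mathfrak g$ be its Lie algebra. Put $\widetilde G=\mathbb G_m\cdot G\subset\mathrm{GSp}(V)$, and let $\nu$ be the multiplier. The trace form of $V$ is non-degenerate on $\mathfrak g$ modulo $p$. Hence $\mathfrak g$ is self-dual and is a direct summand of $\mathrm{End}(V)$. In this section we work over $\overline{\mathbb F}_p$.

Let $\Gamma$ be the group of maps $x\mapsto ax+b$ of $\mathbb Z/7$ with $a\in\{1,2,4\}$. Put
$$O_1=\{1,2,4\},\qquad O_2=\{3,5,6\}.$$
The set $\mathcal L_s$ of translates of $O_s$ is the set of lines of a Fano plane, and $\Gamma$ preserves it. Let $\mathcal L$ be either $\mathcal L_1$ or $\mathcal L_2$. For $i\in\mathbb Z/7$ let $W_i$ be a two-dimensional space with a basis. Let $\widetilde A\subset\prod_i\mathrm{GL}(W_i)$ be the subgroup on which the seven determinants are equal, and denote their common value by $\det$.

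**Lemma 3.1.** *There is a homomorphism $j:\widetilde A\rtimes\Gamma\to\widetilde G$ with $\nu\circ j=\det$ such that, as $\widetilde A$-modules,*
$$V=\bigoplus_{\ell\in\mathcal L}V_\ell,\qquad V_\ell={\det}^{-1}\otimes\bigotimes_{i\in\ell}W_i,$$
$$\mathfrak g=\bigoplus_i\mathfrak{sl}(W_i)\oplus\bigoplus_{\ell\in\mathcal L}\mathfrak g_\ell,\qquad \mathfrak g_\ell={\det}^{-2}\otimes\bigotimes_{i\notin\ell}W_i .$$
*The group $\Gamma$ permutes the summands through its action on $\mathbb Z/7$. The stabilizer of $\ell$ acts on $\mathfrak g_\ell$ by permuting the tensor factors.*

*Proof.* Seven orthogonal roots give a homomorphism $j:\mathrm{SL}_2^7\to G$ with these decompositions. The normalizer of its image induces all automorphisms of the Fano plane (see [Ma]). Consider the elements of the normalizer which act on $\mathrm{SL}_2^7$ by a pure permutation lying in $\Gamma$. They form an extension of $\Gamma$ by the centre of the image, which is a $2$-group. This extension splits by the Schur–Zassenhaus theorem. Since $j(-1,\dots,-1)=-1$, we may extend $j$ by sending $(z,\dots,z)$ to the scalar $z$.

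An element of order $3$ fixing $\ell$ acts on $\mathfrak g_\ell$ as the permutation of the factors times a scalar $\kappa$ with $\kappa^3=1$. It preserves the invariant bilinear form of $\mathfrak g_\ell$, so $\kappa^2=1$. Hence $\kappa=1$. ∎

Let $H/\mathbb Q$ be a Galois extension with group $\Gamma$, and let $F$ be the fixed field of the stabilizer of $0$. Both fields are totally real. Let $\bar\sigma:G_F\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ have determinant $\bar\mu|_{G_F}$, and write
$$\mathrm{Ind}_{G_F}^{G_{\mathbb Q}}\bar\sigma=\bigoplus_iW_i .$$
The representation $\bigoplus_i\wedge^2W_i$ is the twist of the permutation representation by $\bar\mu$. So there are generators $e_i$ of $\wedge^2W_i$ with $ge_i=\bar\mu(g)e_{gi}$. Bases of the $W_i$ with determinants $e_i$ give a homomorphism $G_{\mathbb Q}\to\widetilde A\rtimes\Gamma$. Composing it with $j$, we obtain
$$\bar\rho:G_{\mathbb Q}\longrightarrow\widetilde G(\overline{\mathbb F}_p),\qquad \nu\circ\bar\rho=\bar\mu .\tag{3.1}$$
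Complex conjugation has eigenvalues $1,-1$ on each $W_i$. Its trace on $\mathfrak g$ is therefore $-7$, and
$$\dim\mathfrak g^{c=1}=63.\tag{3.2}$$

## 4. A Hilbert modular form over a septic field

From now on $F=\mathbb Q(\alpha)$, where $\alpha$ is a root of
$$P(X)=X^7-X^6-15X^5+20X^4+33X^3-22X^2-32X-8 .$$
This field has discriminant $313^4$, and its Galois closure $H$ has group $\Gamma$ (see the tables [JR]). The cubic subfield $k$ of $H$ is $H\cap\mathbb Q(\zeta_p)$.

An inertia group at $p$ has order $3$. It is its own normalizer in $\Gamma$, so it is also the decomposition group. We have
$$P(X)\equiv(X-95)(X-201)^3(X-185)^3\pmod{313}.$$
Accordingly $p=\mathfrak p_0\mathfrak p_1^3\mathfrak p_2^3$ in $F$, where $\alpha\equiv95,201,185$ modulo $\mathfrak p_0,\mathfrak p_1,\mathfrak p_2$. We arrange the labels so that $G_p$ fixes $0$ and its orbits $O_1,O_2$ correspond to $\mathfrak p_1,\mathfrak p_2$. Let $K$ be the corresponding completion of $H$. It is a totally ramified cubic extension of $\mathbb Q_p$.

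Put $M=\mathbb Q(\sqrt{-939})$, where $939=3p$. The reduced forms of discriminant $-939$ are
$$(1,1,235),\quad(3,3,79),\quad(5,\pm1,47),\quad(13,\pm7,19),\quad(15,\pm9,17).$$
By genus theory the class group is cyclic of order $8$. Let $\phi:G_M\to\overline{\mathbb F}_3^\times$ be an unramified character of order $8$, and put $\bar\tau=\mathrm{Ind}_{G_M}^{G_{\mathbb Q}}\phi$. Its determinant is $\bar\varepsilon_3\chi$.

On the genus field $M(\zeta_3)$ the character $\phi$ has order $4$. Hence $\bar\tau$ is irreducible on $G_{\mathbb Q(\zeta_3)}$. Its image is a $2$-group, so it is also irreducible on $G_{H(\zeta_3)}$.

**Proposition 4.1.** *There is a Hilbert newform $f$ over $F$ of parallel weight $2$, whose $l$-adic representations have determinant $\varepsilon_l\chi$, with the following properties.*

1. *It is unramified outside $p$. Its inertial type is $1\oplus\chi$ at $\mathfrak p_0$ and $\mathfrak p_1$, and $\xi\oplus\chi\xi^{-1}$ at $\mathfrak p_2$, where $\xi$ has order $3$ on inertia.*
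2. *One of its $3$-adic representations lifts $\bar\tau|_{G_F}$ and is ordinary and crystalline above $3$.*

*Proof.* The representation $\bar\tau|_{G_F}$ is induced from a CM field, so it is modular. The primes $3$ and $p$ ramify in $M$. Hence at each place above $3p$ we have $\bar\tau\cong\lambda\oplus\lambda^{-1}\bar\varepsilon_3\chi$ with $\lambda$ unramified.

At the places other than $\mathfrak p_2$ we take the lift $\tilde\lambda\oplus\tilde\lambda^{-1}\varepsilon_3\chi$. At $\mathfrak p_2$ we take $\tilde\lambda\xi\oplus(\tilde\lambda\xi)^{-1}\varepsilon_3\chi$ for a ramified cubic character $\xi$. Such a character exists because $3\mid p-1$, and its reduction is trivial. Now apply Theorem 2.4. ∎

Let $\sigma$ be a $p$-adic representation of $f$ and $\bar\sigma$ its semisimplified reduction. Then $\bar\sigma$ is unramified outside $p$ and has determinant $\bar\mu$. By [Sa], $\sigma$ is potentially Barsotti–Tate above $p$, of the types in Proposition 4.1. So Lemma 2.5 applies with the following data.

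| prime | $e$ | $(k_1,k_2)$ | $D=A-B$ |
|---|---|---|---|
| $\mathfrak p_0$ | $1$ | $(156,0)$ | $155,\ 157$ |
| $\mathfrak p_1$ | $3$ | $(156,0)$ | $153,\ 155,\ 157,\ 159$ |
| $\mathfrak p_2$ | $3$ | $(104,52)$ or $(260,208)$ | $49,\ 51,\ 53,\ 55$ |

At each prime the ratio of the two inertial characters is $[D,D]$ or $[D,-D]$. At $\mathfrak p_2$ its order is divisible by $13$ in the first case and by $157$ in the second.

**Proposition 4.2.** *The representation $\bar\sigma$ is irreducible. Either its image contains a conjugate of $\mathrm{SL}_2(\mathbb F_p)$, or its projective image is a dihedral group whose order is prime to $p$ and is not a power of $2$.*

*Proof.* We use the familiar device of evaluating a character at a unit. The element $2/\alpha$ is a root of
$$Y^7+8Y^6+11Y^5-33Y^4-40Y^3+60Y^2+8Y-16,$$
whose value at $Y=1$ is $-1$. Hence $u=1-2/\alpha$ is a unit. We have $u\equiv-94\pmod{\mathfrak p_1}$ and $u\equiv-43\pmod{\mathfrak p_2}$.

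Suppose that $\bar\sigma$ is a sum of two characters. By Lemma 2.5, one of them has inertial exponents at $\mathfrak p_0,\mathfrak p_1,\mathfrak p_2$ which are congruent modulo $156$ to
$$0,\qquad y,\qquad x\pm52\qquad(0\le x,y\le3).$$
As an idele class character it is trivial on $u$. The real places contribute only a sign, so
$$43^x\,94^y\equiv\pm43^{\pm52}\pmod{313}.$$
Since $43^3\equiv5$ and $5^4\equiv-1$, we have $43^{52}\equiv-98$. Thus the right-hand side is $\pm98$ or $\pm99$. Up to sign, the left-hand side is as follows.

| | $y=0$ | $y=1$ | $y=2$ | $y=3$ |
|---|---|---|---|---|
| $x=0$ | 1 | 94 | 72 | 118 |
| $x=1$ | 43 | 27 | 34 | 66 |
| $x=2$ | 29 | 91 | 103 | 21 |
| $x=3$ | 5 | 156 | 47 | 36 |

This is a contradiction, so $\bar\sigma$ is irreducible. The order of its projective image is divisible by $13$ or $157$. The second assertion therefore follows from Dickson's classification. ∎

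We refer to the two alternatives as the *large case* and the *dihedral case*.

## 5. The residual representation

Let $W_i$ and $\bar\rho$ be attached to $\bar\sigma$ as in (3.1). The representation $\bar\rho$ is unramified outside $p$. It depends on the choice of $\mathcal L$, which we make below.

Let $\delta_i=[D_i,\pm D_i]$ be the ratio of the two characters of $I_K$ on $W_i^{\rm ss}$. Conjugation by $I_p$ fixes the tame characters of $I_K$, so we may take $\delta_i$ to be constant on $O_1$ and on $O_2$. A fundamental character of level two of $\mathbb Q_p$ restricts to $\psi^3$ on $I_K$. Hence
$$|D_0-468|\le3,\qquad |D_i-156|\le3\ \ (i\in O_1),\qquad |D_i-52|\le3\ \ (i\in O_2).\tag{5.1}$$

**Proposition 5.1.** *The representation $V$ is irreducible under $\bar\rho(G_{\mathbb Q(\zeta_p)})$ for $\mathcal L=\mathcal L_1$ in the large case, and for at least one choice of $\mathcal L$ in the dihedral case.*

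*Proof.* The group $G_{\mathbb Q(\zeta_p)}$ maps onto $\mathbb Z/7\subset\Gamma$. So it permutes the $V_\ell$ transitively.

*The large case.* Let $\Delta$ be the last term of the derived series of the image of $G_H$ in $\prod_i\mathrm{GL}(W_i)$. It lies in the image of $G_{H(\zeta_p)}$, and it projects onto a group $\mathrm{SL}_2(\mathbb F_q)$ in each factor. By Goursat's lemma, $\Delta$ is a central quotient of a product of copies of $\mathrm{SL}_2(\mathbb F_q)$. Each $W_i$ is a Frobenius twist of the standard representation of one copy.

Isomorphism of the $W_i$ on $\Delta$ defines a $\Gamma$-invariant equivalence relation on $\mathbb Z/7$. If it were not trivial, all the $W_i$ would be twists of one another as representations of $G_H$. This would give $\delta_1=\delta_3^{\pm1}$, contrary to (5.1) and Lemma 2.6. So the $W_i$ are pairwise non-isomorphic on $\Delta$. By Steinberg's tensor product theorem the $V_\ell$ are irreducible and pairwise non-isomorphic on $\Delta$. This proves the assertion.

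*The dihedral case.* Each $W_i$ has a canonical pair of lines, which $G_H$ permutes through a non-trivial quadratic character $\eta_i$. Let $H'$ be the field cut out by all the $\eta_i$. Let $C\subset\mathbb F_2^{\mathbb Z/7}$ be the image of $G_{H(\zeta_p)}$ under $(\eta_i)$. It is a cyclic code.

Suppose that $C$ consists of constant words. Then $\eta_{i+1}/\eta_i\in\{1,\chi\}$, and this ratio is independent of $i$. Its seventh power is trivial, so all the $\eta_i$ are equal. As $|\Gamma|$ is odd, they extend to a quadratic character of $G_{\mathbb Q}$ unramified outside $p$, which must be $\chi$. But the projective image of $I_K$ on $W_3$ is cyclic of order greater than $2$. So $\eta_3$ is trivial on $I_K$, whereas $\chi$ is not. This is a contradiction.

Therefore $C$ contains one of the two irreducible cyclic codes $C_0$ of dimension $3$. The non-zero words of $C_0$ are the complements of the lines of one of $\mathcal L_1,\mathcal L_2$. We take $\mathcal L$ to be the other one. Then $C_0$ projects isomorphically onto $\mathbb F_2^\ell$ for each $\ell\in\mathcal L$. Hence $G_{\mathbb Q(\zeta_p)}$ is transitive on the $56$ lines of $V$ obtained as tensor products of canonical lines.

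It remains to show that $G_{H'(\zeta_p)}$ acts on these lines by distinct characters. Let $\beta_i$ be the ratio of the two characters of $G_{H'}$ on $W_i$. The squares of the $56$ characters are $\bar\mu\prod_{i\in\ell}\beta_i^{\pm1}$. So a coincidence gives a relation $\prod_i\beta_i^{n_i}=1$ on $G_{H'(\zeta_p)}$, with $|n_i|\le2$ and some $n_t\ne0$.

Conjugation by $x\in C_0$ replaces $n_i$ by $(-1)^{x_i}n_i$. Multiply these eight relations with exponents $(-1)^{x_t}$. The seven coordinates are distinct linear forms on $C_0$, so we obtain $\beta_t^{16}=1$ on $G_{H'(\zeta_p)}$. Thus $\beta_t^{16}$ is a power of $\omega$ and is invariant under $G_H$. It is also inverted by an element of $G_H$, so $\beta_t^{32}=1$. Since $H'/H$ is a $2$-extension, the projective image of $G_H$ on $W_t$ is a $2$-group. This is impossible, because its order is divisible by $13$ or $157$. ∎

We fix $\mathcal L$ as in Proposition 5.1. Since $\mathfrak g$ contains no non-zero scalar, Schur's lemma gives
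$$H^0(G_{\mathbb Q(\zeta_p)},\mathfrak g)=0.\tag{5.2}$$

The next proposition is the reason for putting the cubic character only at $\mathfrak p_2$.

**Proposition 5.2.** *In the large case, $\omega$ is not a Jordan–Hölder constituent of $\mathfrak g$ as an $I_p$-module.*

*Proof.* We may replace each $W_i$ by its semisimplification under the stabilizer of $i$ in $G_p$. Recall that $\omega|_{I_K}=[3,3]$. By (5.1) and Lemma 2.6, this is none of the characters $1,\delta_i^{\pm1}$. This settles the summands $\mathfrak{sl}(W_i)$.

The space $\mathfrak g_\ell$ is a sum of tensor products of $I_K$-eigenlines, and $I_p$ permutes these products. The character $\theta$ of $I_K$ on such a product satisfies $\theta^2=\prod_{i\notin\ell}\delta_i^{\epsilon_i}$ with signs $\epsilon_i$. Put
$$t=\sum_{i\in O_2\setminus\ell}\epsilon_i .$$
Suppose that $\theta=\omega|_{I_K}$. By Lemma 2.6, $\sum_i\epsilon_iD_i-6$ is within $6$ of a multiple of $312$. By (5.1), $52t$ is then within $24$ of a multiple of $156$. So $3\mid t$.

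The complements of the lines of $\mathcal L_1$ are
$$0356;\qquad0146,\ 0125,\ 0234;\qquad1236,\ 1345,\ 2456 .$$
In the second group we have $t=\pm1$. In the third group $3\mid t$ forces $t=0$. The two factors from $O_2$ then contribute $\bar\mu$, so that $\theta\in\{1,\delta_1^{\pm1}\}$, which we have already excluded.

There remain the two products with $t=\pm3$ for the set $\{0\}\cup O_2$. They are stable under $I_p$. By the last assertion of Lemma 3.1, a generator $s$ of tame inertia acts on such a product by
$$\theta_0(s)\,\theta_3(s^3)\,\bar\mu(s)^{-2},$$
where $\theta_0$ is a character of $I_p$ on $W_0$ and $\theta_3$ is a character of $I_K$ on $W_3$.

The map $s\mapsto\psi(s^3)$ is a fundamental character of level two of $\mathbb Q_p$. In the notation for $\mathbb Q_p$, the square of the above character is therefore $[a,b]$ with $|a|,|b|\le212$ and $a=\pm D_0/3\pm D_3$. Thus $|a|$ is within $4$ of $104$ or $208$. By Lemma 2.6 this square is not $\omega^2=[2,2]$. ∎

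## 6. Residual automorphy

Let $N/\mathbb Q$ be a finite Galois extension containing $H(\zeta_{3p})$ and trivializing $\bar\tau$ and all the $W_i$. By [CHT, Lemma 4.1.2] there is a solvable totally real Galois field, linearly disjoint from $N$, whose completions above $3$ and $p$ contain those of $N$. Let $E_0$ be its compositum with an imaginary quadratic field in which $3$ and $p$ split, chosen so that $E_0$ is still disjoint from $N$. Put
$$E_1=kE_0,\qquad E=HE_0 .$$
Then $E/E_1$ is cyclic of degree $7$, and $\zeta_3,\zeta_p\notin E$. The representation $V$ is irreducible on $G_{E_1(\zeta_p)}$, and
$$V|_{G_{E_1}}\cong\mathrm{Ind}_{G_E}^{G_{E_1}}V_\ell\tag{6.1}$$
for any $\ell\in\mathcal L$. In particular each $W_i$ is irreducible on $G_{E(\zeta_p)}$.

**Theorem 6.1.** *The polarized representation $(\bar\rho|_{G_{E_1}},\bar\mu)$ is PD automorphic.*

We obtain a triple product through a congruence with a CM form, in the spirit of [Di]. The first auxiliary place below is a variant of the good dihedral primes of [KW].

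Fix $\ell=\{i_1,i_2,i_3\}$. Let $f_i$ be the conjugate of the base change of $f$ to $E$ whose $p$-adic representation lifts $W_i$. This representation is PD by Lemma 2.1. The $3$-adic representation of $f_i$ lifts $\bar\tau|_{G_E}$.

**Lemma 6.2.** *There are regular algebraic cuspidal polarized representations $\pi_1,\pi_2$ of $\mathrm{GL}_2(\mathbb A_E)$, potentially unramified at all finite places, with the following properties.*

1. *The $p$-adic representation of $\pi_s$ is a PD lift of $(W_{i_s},\bar\mu)$ with weights $\{0,2s\}$ at every embedding. Its multiplier extends to $G_{\mathbb Q}$.*
2. *Let $\bar r_s$ be the mod $3$ representation of $\pi_s$. In suitable bases the image of $\bar r_1\times\bar r_2\times\bar\tau$ contains $\mathrm{SL}_2(\mathbb F_{q_1})\times\mathrm{SL}_2(\mathbb F_{q_2})\times1$ as a normal subgroup of index prime to $3$, with $q_1,q_2\ge9$.*

*Proof.* Let $X$ be the finite set of non-trivial quadratic characters of $G_E$, other than $\chi$, which are unramified outside $3p$. None of them is trivial on $G_{E(\zeta_p)}$. For each $s$, Chebotarev's theorem gives the following places of degree one. We take them all over distinct rational primes not dividing $3p$.

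* A place $v$ whose Frobenius has the same image as $c$ in $\mathrm{Gal}(N/H)$. Then $Nv\equiv-1\pmod p$, and Frobenius has eigenvalues $1,-1$ on $W_{i_s}$. As local lift we take the induction of a ramified character of order $p$ from the unramified quadratic extension.
* For each $\eta\in X$, a place $v_\eta$ with $Nv_\eta\equiv1\pmod p$ and $\eta(\mathrm{Frob}_{v_\eta})=-1$, whose Frobenius is semisimple on $W_{i_s}$. As local lift we take a sum of two characters which are mutually inverse and of order $p$ on inertia.

Above $p$ we take the lift $1\oplus\varepsilon_p^{2s}$. Theorem 2.3(2), with multiplier $\varepsilon_p^{2s}\tilde\omega^{157-2s}$, gives $\pi_s$ satisfying (1).

Characters of order $p$ keep their order modulo $3$. So $\bar r_s$ is irreducible at $v$, and its projective image has an element of order $313$.

Suppose that this image is dihedral, with associated quadratic character $\eta$. Inertia at the auxiliary places and their complex conjugates has odd order, so $\eta$ is unramified outside $3p$. Irreducibility at $v$ gives $\eta(\mathrm{Frob}_v)=-1$. Since $-1$ is a square modulo $p$, we have $\eta\ne\chi$, and so $\eta\in X$. But the decomposition group at $v_\eta$ has abelian image containing a rotation of order $313$. This forces $\eta(\mathrm{Frob}_{v_\eta})=1$, a contradiction.

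By Dickson's classification, the image of $\bar r_s$ has a normal subgroup $\mathrm{SL}_2(\mathbb F_{q_s})$ of index prime to $3$, with $q_s\ge9$. It is generated by the conjugates of inertia at $v$. The other two representations are trivial on these conjugates. This proves (2). ∎

**Lemma 6.3.** *The tensor product of the compatible systems of $\pi_1$, $\pi_2$ and $f_{i_3}$ is attached to a regular algebraic cuspidal polarized representation of $\mathrm{GL}_8(\mathbb A_E)$.*

*Proof.* The places of $E^+$ above $3$ split in $ME^+$. Take an algebraic Hecke character of $ME^+$ whose infinity type is a $3$-ordinary CM type. After a twist of finite order, its reduction is $\phi$. Its induction is a CM Hilbert modular form $g$ over $E^+$ of parallel weight $2$. This form lifts $\bar\tau$ and is potentially ordinary above $3$.

Let $r$ and $r'$ be the tensor products of the $3$-adic representations of $G_E$ attached to $(\pi_1,\pi_2,f_{i_3})$ and to $(\pi_1,\pi_2,g)$. Both are polarized with weights $0,1,\dots,7$, and both lift $\bar r_1\otimes\bar r_2\otimes\bar\tau$.

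Choose a solvable CM extension $E'/E$ over which all four two-dimensional representations are unramified away from $3$, and are crystalline with trivial reduction above $3$. We take it linearly disjoint from the field cut out by $\bar r_1,\bar r_2,\bar\tau$ and $\zeta_3$. By Lemma 2.1(1), we have $r\sim r'$ at all finite places of $E'$.

We check that the image $\Delta$ of $G_{E'(\zeta_3)}$ in $\mathrm{GL}_8(\overline{\mathbb F}_3)$ is adequate. The image $\Delta^+$ of $\mathrm{SL}_2(\mathbb F_{q_1})\times\mathrm{SL}_2(\mathbb F_{q_2})$ is normal in $\Delta$, of index prime to $3$. We have $M_2=\overline{\mathbb F}_3\oplus\mathfrak{sl}_2$, and $H^1(\mathrm{SL}_2(\mathbb F_{q_s}),M_2)=0$ by perfectness and [DDT, Lemma 2.48]. The Künneth formula gives $H^1(\Delta^+,M_8)=0$. Hence $H^1(\Delta,M_8)=0$.

Every coset of $\mathrm{SL}_2(\mathbb F_{q_s})$ in $\mathrm{GL}_2(\mathbb F_{q_s})$ contains a non-scalar semisimple element with non-zero trace. The conjugates of such an element span $M_2$. Therefore the span of the semisimple elements of $\Delta$ contains $M_2\otimes M_2\otimes\bar\tau(\gamma)$ for every $\gamma\in G_{E'(\zeta_3)}$. As $\bar\tau$ is irreducible on this group, the span is $M_8$. Since $3\nmid8$, this proves adequacy.

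The representation $r'$ is automorphic by Ramakrishnan's theorem [Ra] for $\pi_1\boxtimes\pi_2$, followed by base change to $EM$, a twist, and automorphic induction [AC]. The cuspidality criteria hold at each step because $r'$ is irreducible. By Theorem 2.2, $r$ is automorphic over $E'$. By Lemma 2.1(3), it is automorphic over $E$. ∎

*Proof of Theorem 6.1.* Twist the $p$-adic member of the system in Lemma 6.3 by $(\varepsilon_p\chi)^{-1}$. We obtain a PD automorphic lift $r$ of $(V_\ell,\bar\mu)$ over $E$, whose multiplier extends to $G_{\mathbb Q}$. Its weights are the same eight consecutive integers at every embedding.

Choose an algebraic character $\theta$ of $G_E$ with $\theta\theta^c=1$, whose weights at distinct embeddings differ by at least $8$. After replacing it by a power, we may assume that its reduction is trivial. By (6.1), $\mathrm{Ind}_{G_E}^{G_{E_1}}(r\otimes\theta)$ is a polarized lift of $(\bar\rho|_{G_{E_1}},\bar\mu)$. It is irreducible, regular and PD, and it is automorphic by [AC]. ∎

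## 7. Crystalline lifts

We call a cocharacter of $\widetilde G$ *$V$-regular* if its $56$ weights on $V$ are distinct. Every root is a difference of two weights of $V$, so such a cocharacter is regular. The treatment of the tame part below is close to that of Lin [Li].

**Proposition 7.1.** *The representation $\bar\rho|_{G_p}$ has a lift $\rho_p:G_p\to\widetilde G(\overline{\mathbb Z}_p)$ which is crystalline and PD on $V$ and has a $V$-regular Hodge–Tate cocharacter. Infinitely many conjugacy classes of cocharacters modulo the centre occur in this way.*

*Proof.* We first find a cocharacter $\eta$ of $G$, with parabolic subgroup $Q=LU$ of $\widetilde G$, such that $\bar\rho(G_p)\subset Q$ and the projection $\bar\rho_L$ to $L$ has image of order prime to $p$. Here $L$ is the centralizer of $\eta$.

In the dihedral case we take $\eta=0$. In the large case, choose a stable line in each $W_i$ which is reducible under the stabilizer of $i$ in $G_p$, compatibly with the action of $G_p$. Let $\eta$ be the sum of the corresponding coroots of $\mathrm{SL}_2^7$. Then $\bar\rho_L$ is obtained by semisimplifying the $W_i$. A semisimple two-dimensional mod $p$ representation of a $p$-adic field has image of order prime to $p$, as required.

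*Lifting to $L$.* The group $\bar\rho_L(I_p)$ is generated by a semisimple element $s$. The image $\bar n$ of a Frobenius element is semisimple and normalizes $Z_L(s)^\circ$. By [St, Theorem 7.5], it normalizes a maximal torus $T$ of $Z_L(s)^\circ$. This torus contains $s$ and the image of $\eta$.

After conjugation we may assume that $T$ is the standard split torus. Then $T$, $L$ and $Q$ are defined over a sufficiently large ring of $p$-adic integers $\mathcal O$. Lift $\bar n$ to $n\in N_L(T)(\mathcal O)$, and let $\rho_0$ be the unramified representation sending Frobenius to $n$. We have $\bar\rho_L=\bar z\,\bar\rho_0$ for a cocycle $\bar z$ with values in $T(\overline{\mathbb F}_p)$.

Let $d$ be the order of $n$ in the Weyl group, and let $K_d/\mathbb Q_p$ be unramified of degree $d$. We claim that the corestriction
$$\mathrm{Hom}(G_{K_d},T(\overline{\mathbb F}_p))\longrightarrow H^1(G_p,T(\overline{\mathbb F}_p))$$
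is surjective. The kernel $T'$ of the norm map from the induced torus to $T$ is a torus. By local duality, $H^2(G_p,T'(\overline{\mathbb F}_p))$ is dual to $\prod_{l\ne p}H^0(G_p,X^*(T')\otimes\mathbb Z_l(1))$, which is zero. This proves the claim.

Choose a preimage of the class of $\bar z$. It lifts to the product of an unramified character and the composite of a Lubin–Tate character of $K_d$ with a cocharacter $\lambda$ of $T$. Here $\lambda$ may be any element of a fixed coset of $(p^d-1)X_*(T)$.

Corestricting this lift and adjusting by a coboundary, we get a cocycle $z$ lifting $\bar z$. Then $\rho_L=z\rho_0$ lifts $\bar\rho_L$. On $G_{K_d}$ it acts on $V$ by a sum of crystalline characters. Its Hodge–Tate cocharacters are conjugates of $\lambda$ by powers of $n$, and $n$ fixes $\eta$.

We choose $\lambda$ to be $V$-regular and such that
$$\langle\beta-\beta',\lambda\rangle\ge2\quad\text{for all weights $\beta,\beta'$ of $V$ with }\langle\beta-\beta',\eta\rangle>0.\tag{7.1}$$
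This is achieved by adding a large multiple of $(p^d-1)\eta$ to a $V$-regular element of the coset. There are infinitely many such $\lambda$ modulo the centre.

*Lifting to $Q$.* The group $U$ has a filtration by normal subgroups of $Q$ whose quotients are the $\eta$-weight spaces $\mathfrak g^{(m)}$, $m>0$. By Proposition 5.2 and local duality, $H^2(G_p,\mathfrak g^{(m)})$ vanishes with residual coefficients. Hence it vanishes with coefficients in $\mathcal O$. We can therefore lift one step at a time. This gives $\rho_p:G_p\to Q(\mathcal O)$, which lifts $\bar\rho|_{G_p}$ and projects to $\rho_L$.

The representation $\rho_p$ preserves the filtration of $V$ by $\eta$-weights, and the graded pieces are crystalline. If $Y$ is crystalline with all weights at least $2$, then $H^1_f(G_p,Y)=H^1(G_p,Y)$, since both spaces have dimension $\dim Y$. By (7.1) and induction, $\rho_p$ is crystalline. It has a full invariant flag over $K_d$, so it is PD. ∎

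The multiplier of $\rho_p$ is a crystalline character lifting $\omega^{157}$. After twisting $\rho_p$ by an unramified character with trivial reduction, we may assume that it is $\varepsilon_p^m$, where $m\equiv157\pmod{312}$.

## 8. Main results

Fix $\rho_p$ as above, and let $\mathcal O$ be sufficiently large. Let $R^\square$ be the ring of $\widetilde G$-valued lifts of $\bar\rho$ which are unramified outside $p$ and have multiplier $\varepsilon_p^m$. Let $R_p^\square$ be the corresponding local ring. We use the following results of Balaji and of Bellovin and Gee. The hypothesis $H^0(G_{\mathbb Q},\mathfrak g(1))=0$ needed for the first one holds by (5.2).

**Theorem 8.1** ([BG, Proposition 4.1.1 and Theorem A]).

1. *There is a presentation $R^\square\cong R_p^\square[[x_1,\dots,x_a]]/(y_1,\dots,y_b)$ with $b-a\le\dim\mathfrak g^{c=1}$.*
2. *The crystalline lifts with a fixed regular Hodge–Tate cocharacter are the $\overline{\mathbb Q}_p$-points of a reduced $\mathcal O$-flat quotient of $R_p^\square$. This quotient is equidimensional of dimension $1+\dim G+\dim G/B=1+133+63$, where $B$ is a Borel subgroup.*

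**Theorem 8.2.** *There is a lift $\rho:G_{\mathbb Q}\to\widetilde G(\overline{\mathbb Z}_p)$ of $\bar\rho$ with the following properties.*

1. *It is unramified outside $p$ and crystalline at $p$, with the same Hodge–Tate cocharacter as $\rho_p$.*
2. *Up to a Tate twist it is $r_{p,\iota}(\pi)$ for some $\pi\in\Pi_{56}$.*
3. *Its image is Zariski dense in $\widetilde G$.*

*As $\rho_p$ varies, infinitely many $\pi$ occur.*

*Proof.* Let $\mathcal C$ be a component through $\rho_p$ of the ring in Theorem 8.1(2). We may assume that it is geometrically irreducible. By Proposition 5.1, the centralizer of $\bar\rho$ is the centre. So there is a universal ring $R$ for deformations which are unramified outside $p$, have multiplier $\varepsilon_p^m$, and lie on $\mathcal C$. Its framed version is a power series ring in $133$ variables over $R$. By Theorem 8.1 and (3.2),
$$\dim R\ge(1+133+63)-63-133=1.$$

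We next show that $R$ is finite over $\mathcal O$. We have $p>2(56+1)$. By Theorem 6.1, we may apply Theorem 2.3(3) to $\bar\rho|_{G_{E_1}}$ and the restrictions of $\rho_p$. Let $R'$ be the resulting polarized deformation ring, which is finite over $\mathcal O$.

The component $\mathcal C$ is irreducible, reduced and $\mathcal O$-flat. So at each place above $p$, restriction maps it into the component through $\rho_p$ of the crystalline lifting ring for $\mathrm{GL}_{56}$. Hence restriction of the universal deformation gives a map $R'\to R$.

Over $R/\mathfrak m_{R'}R$ the universal representation is constant on $G_{E_1}$, so it has finite image. Modulo any prime ideal of this ring, its traces are sums of roots of unity and therefore lie in the residue field.

On the other hand, $R$ is topologically generated by traces. Indeed, $\mathfrak g$ is a direct summand of $\mathrm{End}(V)$, so $R$ is a quotient of the $\mathrm{GL}_{56}$-deformation ring of the absolutely irreducible representation $\bar\rho$. It follows that $R/\mathfrak m_{R'}R$ is Artinian. Thus $R$ is finite over $R'$, and hence over $\mathcal O$.

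Since $\dim R\ge1$, the ring $R$ has a $\overline{\mathbb Z}_p$-point. It gives a lift $\rho$ satisfying (1). This lift is PD, because it lies on $\mathcal C$. By Theorem 2.3(1) it is automorphic over $E_1$. Since $E_1/\mathbb Q$ is solvable, it is automorphic over $\mathbb Q$ by Lemma 2.1(3).

By local–global compatibility [Ca], the corresponding cuspidal representation is unramified at every prime, including $p$. As $m$ is odd, a Tate twist makes the multiplier $\varepsilon_p^{-55}$. The twisted cuspidal representation is self-dual with trivial central character. This proves (2).

Let $\mathcal G$ be the Zariski closure of the image of $\rho$. A faithful representation of $\mathcal G/\mathcal G^\circ$ lies in the tensor category generated by $\rho$. It is crystalline at $p$ with finite image, so it is unramified at $p$. By Minkowski's theorem, $\mathcal G$ is connected.

The group $\mathcal G$ is irreducible on $V$. So it is reductive with scalar centre, and its derived group is a connected subgroup of $G$ which is irreducible on $V$. By Dynkin's classification [Dy], every maximal connected proper subgroup of $E_7$ is reducible on $V$. Hence the derived group is $G$. The multiplier has infinite order, so $\mathcal G=\widetilde G$. This proves (3).

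The last assertion follows from Proposition 7.1, since $\pi$ determines the Hodge–Tate weights up to a common shift. ∎

**Corollary 8.3.** *There are infinitely many $\pi\in\Pi_{56}$ whose Satake parameters at the primes $q\neq 313$ come from elements of $E_7(\mathbb C)$, with classes Zariski dense in the space of semisimple conjugacy classes of $E_7(\mathbb C)$.*

*Proof.* The Satake parameter at $q$ is the semisimple part of $q^{-m/2}\iota\rho(\mathrm{Frob}_q)\in G(\mathbb C)$, where $\mathrm{Frob}_q$ is the arithmetic Frobenius. Let $Z$ be the Zariski closure of the set of these classes. By Theorem 8.2(3) and Chebotarev's theorem, $Z\cup(-Z)$ is the whole space of semisimple classes. This space is irreducible, so it equals $Z$. ∎

**Remark 8.4.** (1) We determine the monodromy group only at $p=313$, and we do not prove equidistribution of the Satake parameters.

(2) The method does not apply to $F_4$ or $E_8$, which have no non-trivial representation with all weights of multiplicity one.
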